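\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\Sp{\mathbb S^2}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cT{\mathcal T}

\begin{document}
\title[Smoothing effect for fermions without angular cutoff]
{Smoothing effect of weak solutions for the spatially inhomogeneous Boltzmann--Fermi--Dirac equation without angular cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q20, 35B65, 35H10, 82C40}
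\keywords{Boltzmann--Fermi--Dirac equation, non-cutoff cross section, weak solution, smoothing effect.}

\begin{abstract}
We study the Boltzmann equation for fermions on the three-dimensional torus, with the non-cutoff cross section of a smooth potential decaying like $|x|^{-p}$, $3/2<p<2$. We prove that every weak solution which has finite moments and obeys the energy inequality on level sets is $C^\infty$ in all variables for positive time. No bound on the hydrodynamic quantities is assumed. Such solutions exist globally for large rough data that may contain vacuum.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the Cauchy problem for a gas of fermions,
\begin{equation}\label{eq}
\cT f:=\partial_tf+v\cdot\nabla_xf=Q(f),\qquad f|_{t=0}=f_0,
\end{equation}
where $t>0$, $x\in\TT^3$ and $v\in\RR^3$. By the Pauli principle the unknown satisfies $0\le f\le1$. The collision operator is
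\[
Q(f)=\int_{\RR^3}\int_{\Sp}B\,\Gamma\,d\sigma dv_*,\qquad
\Gamma=f'f'_*(1-f)(1-f_*)-ff_*(1-f')(1-f'_*),
\]
with the usual abbreviations $f'=f(t,x,v')$ and so on, and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
We take the cross section given by the weak-coupling limit \cite{BCEP},
\begin{equation}\label{B}
B=\tfrac18|v-v_*|\big(a(v'-v)-a(v'-v_*)\big)^2 ,
\end{equation}
where the real radial function $a$ is the Fourier transform of the interaction potential. We assume that for some $0<s<1/2$ and every $m$,
\begin{equation}\label{a}
|a(k)|\le C_m|k|^{-1-s}\la k\ra^{-m},\qquad |a(k)|\ge c|k|^{-1-s}\ \text{ if }|k|\le1 .
\end{equation}
Here $\la k\ra=(1+|k|^2)^{1/2}$. The model case is the potential $\la x\ra^{-p}$ with $p=2-s$. For small deviation angles $\theta$, the cross section behaves like $|v-v_*|^{-1-2s}\theta^{-2-2s}$. It is therefore very soft and not integrable on the sphere.

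Our aim is to show that weak solutions of \eqref{eq} become smooth in $(t,x,v)$ as soon as $t>0$, however large the datum is. To define them we put
\[
\|g\|_m=\operatorname*{ess\,sup}_{x,v}\la v\ra^m|g|,\qquad \|g\|_{L^p_m}=\|\la v\ra^mg\|_{L^p(\TT^3\times\RR^3)},
\]
and we introduce the dissipation attached to $f$,
\[
\cD(g)=\frac18\iiint|v-v_*|\,a(v'-v)^2\big\{f_*(1-f'_*)+f'_*(1-f_*)\big\}(g'-g)^2d\sigma dv_*dv .
\]

\begin{defi}\label{def}
Let $f\in C([0,T];L^1(\TT^3\times\RR^3))$ with $0\le f\le1$ and $f(0)=f_0$. We call $f$ a weak solution of \eqref{eq} if

{\em (i)} $f\in L^\infty([0,T];L^1_m)$ for every $m$, and $\int_0^T\!\int\cD(f)\,dxdt<\infty$;

{\em (ii)} $\cT f=Q(f)$ in the sense of distributions;

{\em (iii)} for every Lipschitz function $\psi(t,x,v)$ with values in $[0,1]$ and for either sign, $g=(\pm(f-\psi))_+$ satisfies, in the sense of distributions,
\[
\tfrac12\cT(g^2)\le\pm g\,\big(Q(f)-\cT\psi\big).
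\]
\end{defi}

The distributions $Q(f)$ and $gQ(f)$ are defined after Lemma \ref{basic}. Condition (iii) is an identity for classical solutions. It plays the same role as the truncated entropy inequality for the suitable solutions of \cite{GGIV}.

On the datum we assume that, for some $\kappa>0$ and some ball $\mathsf B\subset\TT^3\times\RR^3$,
\begin{equation}\label{data}
\kappa{\bf 1}_{\mathsf B}\le f_0\le1-\kappa,\qquad \|f_0\|_m<\infty\ \text{ for every }m .
\end{equation}
Let $\cS$ denote the Schwartz space on $\TT^3\times\RR^3$.

\begin{theo}\label{main}
Let the cross section satisfy \eqref{B} and \eqref{a}, and let $f_0$ be a measurable function satisfying \eqref{data}.

\noindent{\em 1)} Every weak solution on $[0,T]$ satisfies $\sup_{[0,T]}\|f(t)\|_m<\infty$ for all $m$, and
\[
f\in C^\infty(]0,T];\cS).
\]

\noindent{\em 2)} There exists a function $f$ which is a weak solution on $[0,T]$ for every $T>0$.

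\noindent{\em 3)} If moreover $f_0\in\cS$, the weak solution is unique and belongs to $C^\infty([0,\infty[;\cS)$.
\end{theo}

For kernels integrable over $\RR^3\times\Sp$, global existence and uniqueness for the Boltzmann--Fermi--Dirac equation are due to Dolbeault \cite{D}. Weak solutions for more general kernels were constructed by Lions \cite{L}, by Alexandre \cite{A} without cutoff, and by Lu \cite{Lu} for very soft potentials. These works contain no smoothing effect. Smooth solutions of quantum Boltzmann equations are known in perturbative regimes, see \cite{OW,Z}. For the cross section \eqref{B}, the spatially homogeneous problem is treated in \cite{HLPZ} under the cutoff condition $\int_0^\infty a^2dr<\infty$. For the classical inhomogeneous equation without cutoff, the regularity theorem of Imbert and Silvestre \cite{IS2} assumes pointwise bounds on mass, energy and entropy, and excludes very soft potentials.

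The closest result is that of Golding and Henderson \cite{GH}. They observed that the Pauli bound is exactly strong enough to propagate decay for the Landau--Fermi--Dirac equation with Coulomb potential, and constructed global smooth solutions of that equation. They leave the Boltzmann operator aside. To our knowledge, Theorem \ref{main} is the first smoothing result for large solutions of \eqref{eq} without cutoff. Its first part concerns all weak solutions, and not only those produced by one approximation scheme.

The method comes from the paper \cite{AMUXY} of Alexandre, Morimoto, Ukai, Xu and Yang on the classical homogeneous equation, see also \cite{MUXY}. There a weak solution is tested against a mollifier whose order grows linearly in time. A uniform coercive estimate absorbs the commutator, and losses of weight are paid for by the moments. We carry this out in the variables $(x,v)$ for the cubic operator $Q$. The commutator is of lower order only when the solution is H\"older continuous. We obtain this continuity by perturbation from the linear theorem of \cite{IS1}, once pointwise decay and a lower bound are known.

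The decay is the main new difficulty. Let $\rho=\int f\,dv$. The barrier argument of \cite{GH} relies on a drift of size $\rho^{1/3}$. Here the Pauli factors destroy the symmetry of the jump kernel, and we can only bound the drift by $\rho^{2/3}$. We use a barrier where $\rho$ is small. Where $\rho$ is large, we use De Giorgi's method, with a coercive estimate whose constant is polynomial in the size of the distribution.

We do not treat $1/2\le s<1$, potentials singular at the origin, or uniqueness for rough data. We also do not know whether (iii) follows from (i) and (ii).

We write $A\lesssim B$ for $A\le CB$, and $\|\cdot\|$, $(\cdot,\cdot)$ for the norm and the scalar product of $L^2(\TT^3\times\RR^3)$. The ball $\{|v|<R\}$ is $B_R$. We fix a radial $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and set $\chi_R=\chi(\cdot/R)$.

Section \ref{s2} contains the coercive estimate and Section \ref{s3} the commutator estimate. In Section \ref{s4} we prove the smoothing effect under additional pointwise bounds. These bounds are established in Section \ref{s5}, which gives part 1) of the theorem. Parts 2) and 3) are proved in Section \ref{s6}.

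\section{A uniform coercive estimate}\label{s2}

In this section $(t,x)$ is fixed, $0\le f\le1$ and $\rho=\int f\,dv<\infty$.

Put $k=v'-v$, $q=v'_*-v$, $\omega=k/|k|$, and write $\Delta g=g'-g$. Then $k\perp q$, $v_*=v+k+q$ and
\[
\tfrac14|v-v_*|\,d\sigma dv_*=d\nu:=\delta(k\cdot q)\,dkdq=|k|^{-1}dk\,dq|_{k^\perp}.
\]
Both $\Gamma$ and $\nu$ are invariant under the exchange of $k$ and $q$. Hence
\[
Q(f)=\int W\,\Gamma\,d\nu,\qquad W=\frac{(a(k)-a(q))^2a(k)^2}{a(k)^2+a(q)^2},
\]
with $W=0$ if $a(k)=a(q)=0$. We have $0\le W\le2a(k)^2$ and $|W-a(k)^2|\le2|a(k)a(q)|$. The measure $|a(k)a(q)|d\nu$ is finite, and
\begin{equation}\label{exch}
\int|W-a(k)^2|\,(|h|+|h'|)\,d\nu\le C|h|+{\sf e}*|h|,
\end{equation}
where ${\sf e}(k)=C|a(k)|/|k|$ is integrable with all its moments.

Let $S=f(1-f')+f'(1-f)$ and $S_*=f_*(1-f'_*)+f'_*(1-f_*)$. Expanding, one finds
\begin{equation}\label{Gamma}
\Gamma=\tfrac12S_*\Delta f+\tfrac12S\,(f'_*-f_*)=\Theta\,\Delta f+f(1-f)(f'_*-f_*),
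\end{equation}
where $\Theta=(1-f)f'_*(1-f_*)+ff_*(1-f'_*)\in[0,1]$. With $\beta(k)=a(k)^2/|k|$, define
\[
K(v,v')=\frac{\beta(k)}2\int_{k^\perp}S_*\,dq,\qquad J(v,v')=\beta(k)\int_{k^\perp}(f'_*-f_*)\,dq .
\]
The kernel $K$ is symmetric and $J$ is antisymmetric. Since $|f'_*-f_*|\le S_*\le f_*+f'_*$,
\begin{equation}\label{JK}
|J|\le2K,\qquad K_f:=\beta(k)\int_{k^\perp}\Theta\,dq=K+\tfrac12(1-2f)J\in[0,2K].
\end{equation}
Note that $\cD(g)=\iint K(\Delta g)^2dvdv'$. Let $\cL g=\int K\Delta g\,dv'$, understood through
\[
\int\varphi\,\cL g\,dv=-\frac12\iint K\,\Delta g\,\Delta\varphi\,dvdv' .
\]
By \eqref{Gamma} the collision operator has the two forms
\begin{align}
Q(f)&=\cL f+\frac12\int JS\,dv'+E,& E&=\int(W-a(k)^2)\Gamma\,d\nu,\label{div}\\
Q(f)&=\cA f+f(1-f)\,\cC f,& \cA h&=\int W\Theta\,\Delta h\,d\nu,\label{nondiv}
\end{align}
where $\cC h=\int W(h'_*-h_*)\,d\nu$. By \eqref{exch}, $|E|\le Cf+{\sf e}*f$. We denote by $Q_\eps$ the operator obtained by restricting all integrals to $|k|>\eps$.

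\begin{lemm}\label{basic}
The following estimates hold, also for the kernels restricted to $|k|>\eps$, uniformly in $\eps$. For $n\ge0$ and $s<s'\le1$,
\begin{gather}
\int K|k|\la k\ra^ndv'\le C_n\rho^{2/3},\qquad \cD(\varphi)\le C_{s'}\rho^{2/3}\|\varphi\|^2_{\dot H^{s'}_v},\label{up}\\
\Big|\int J\,dv'\Big|\lesssim1,\qquad\Big|\int Jk\,dv'\Big|\lesssim\rho^{1/3},\qquad|\cC h|\lesssim\|h\|_{L^\infty},\label{canc}\\
\Big\|\int|J|\,dv'\Big\|_{L^{3/s}_v}\lesssim\|f\|_{L^2_v}.\label{Jp}
\end{gather}
\end{lemm}

\begin{proof}
Let $\cR h(\omega,p)=\int_{\omega\cdot u=p}h$ be the Radon transform and $r=|k|$. The integrals of $h'_*$ and $h_*$ over $k^\perp$ are $\cR h(\omega,\omega\cdot v)$ and $\cR h(\omega,\omega\cdot v+r)$. Integration of $\delta(\omega\cdot z-p)$ over the sphere gives
\begin{equation}\label{sphere}
\int_{\Sp}\cR h(\omega,\omega\cdot v+p)\binom1\omega d\omega=2\pi\int_{|z|>|p|}\frac{h(v+z)}{|z|}\binom1{pz/|z|^2}dz .
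\end{equation}
Since $f\le1$, we have $\int f(v+z)|z|^{-i}dz\lesssim\rho^{1-i/3}$ for $i=1,2$. As $s<1/2$, this proves the first bound in \eqref{up} and the second bound in \eqref{canc}.

For fixed $r$, \eqref{sphere} also bounds $\beta(r)^{-1}\iint K(\Delta\varphi)^2d\omega dv$ both by $C\rho^{2/3}\|\varphi\|^2_{L^2}$ and by $C\rho^{2/3}r^2\|\nabla\varphi\|^2_{L^2}$. Interpolating and integrating in $r$ completes the proof of \eqref{up}.

Next, as in the cancellation lemma of \cite{ADVW},
\[
\int a(k)^2(h'_*-h_*)\,d\nu=2\pi\int\beta(r)r^2\int_{|z|<r}\frac{h(v+z)}{|z|}\,dz\,dr .
\]
This is $O(\|h\|_{L^\infty})$, and the rest of \eqref{canc} follows.

Finally, the Fourier slice theorem gives
\begin{equation}\label{radon}
\|\partial_p\cR h\|_{L^2(\Sp\times\RR)}=c\|h\|_{L^2},\qquad\|\cR h\|_{L^2(\Sp\times\RR)}=c\|h\|_{\dot H^{-1}}\lesssim\|h\|_{L^{6/5}}.
\end{equation}
Let $I(v)=\int_{\Sp}|\cR f(\omega,\omega\cdot v+r)-\cR f(\omega,\omega\cdot v)|d\omega$. The first identity gives $\|I\|_{L^\infty}\lesssim r^{1/2}\|f\|_{L^2}$. Combined with the dual of the second estimate, it gives $\|I\|_{L^6}\lesssim r\|f\|_{L^2}$. Thus $\|I\|_{L^{3/s}}\lesssim r^{1/2+s}\|f\|_{L^2}$. Since $\int\beta(r)r^{5/2+s}dr<\infty$, we get \eqref{Jp}.
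\end{proof}

By the lemma, the last two terms of \eqref{div} are functions in $L^{3/s}_v$. If $\cD(f)<\infty$, then \eqref{div} defines $\int Q(f)\varphi\,dv$ for every $\varphi\in L^1\cap L^\infty$ with $\cD(\varphi)<\infty$. By dominated convergence this integral is the limit of $\int Q_\eps(f)\varphi\,dv$. This is the meaning of (ii) and (iii) in Definition \ref{def}. The integrals in $(t,x)$ converge because H\"older's inequality and $f\le1$ give
\begin{equation}\label{rhoLp}
\Big(\int f\la v\ra\,dv\Big)^p\le C_p\int f\la v\ra^{5p}dv,\qquad1\le p<\infty .
\end{equation}

The next estimate is a counterpart of \cite[Proposition 2.1]{AMUXY}. We shall need the polynomial dependence on $R$.

\begin{prop}\label{coer}
Let $R\ge2$ and $\kappa,\mu\in]0,1[$. If $0\le f\le1-\kappa$ and $\int_{B_R}f\,dv\ge\mu$, then for every $g\in L^2(\RR^3)$
\[
\|\chi_Rg\|^2_{H^s}\le C_{\kappa,\mu}R^9\big(\cD(g)+\|g\|^2_{L^2}\big).
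\]
\end{prop}

\begin{proof}
Let $F=f{\bf 1}_{B_R}$. Let $\theta$ be the angle between $\sigma$ and $v-v_*$, and put $b=\theta^{-2-2s}{\bf 1}_{\theta\le1/(3R)}$. We write $\Delta(\chi_Rg)=\chi_R'\Delta g+g\Delta\chi_R$, where the prime denotes the value at $v'$.

Suppose that $bF_*\ne0$ and that one of the two terms does not vanish. Then $|v-v_*|\le5R$ and $|k|=|v-v_*|\sin(\theta/2)\le1$. Hence $|v-v_*|a(k)^2\gtrsim R^{-2}b$ and $|\Delta\chi_R|\lesssim\theta$. Since $S_*\ge\kappa F_*$ and $\int F\lesssim R^3$, we obtain
\[
\iiint bF_*\big(\Delta(\chi_Rg)\big)^2d\sigma dv_*dv\lesssim R^2\cD(g)+R^3\|g\|^2_{L^2}.
\]
By \cite[Corollary 3]{ADVW}, the left-hand side is at least a universal constant times
\[
\int|\widehat{\chi_Rg}(\xi)|^2\int_{\Sp}b\,\big(\hat F(0)-|\hat F(\xi^-)|\big)d\sigma d\xi .
\]
Here $\xi^-=(\xi-|\xi|\sigma)/2$, and $\theta$ is now the angle between $\sigma$ and $\xi$.

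For some phase $c_0$ we have $\hat F(0)-|\hat F(\zeta)|=\int F(1-\cos(v\cdot\zeta+c_0))dv$. For $\eps\le1$, the set of $v\in B_R$ such that $v\cdot\zeta+c_0$ is within $\eps$ of $2\pi\mathbb Z$ has measure at most $CR^3\eps/\min(1,|\zeta|)$. We choose $\eps$ to make this equal to $\mu/2$. Since $F\le1$, it follows that
\[
\hat F(0)-|\hat F(\zeta)|\gtrsim\mu^3R^{-6}\min(1,|\zeta|^2).
\]
For $|\xi|\ge3R$ the integral over $\Sp$ is therefore at least $c\mu^3R^{-6}|\xi|^{2s}$. The frequencies $|\xi|\le3R$ contribute at most $CR\|g\|^2_{L^2}$ to $\|\chi_Rg\|_{H^s}^2$.
\end{proof}

\section{Mollifier and commutator estimate}\label{s3}

For $z=(y,u)$ let $\tau_zf(x,v)=f(x+y,v+u)$. In this section $0\le f\le1$, $\|f\|_4\lesssim1$, and for some $0<\alpha\le s$,
\begin{equation}\label{holder}
\|\tau_zf-f\|_4\lesssim\la u\ra^4\big(|y|^{1/(1+2s)}+|u|\big)^\alpha .
\end{equation}
We put $\delta=\alpha/48$, $\vartheta=1-12\delta$ and $\gamma=(1+2s)\vartheta$, so that
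\begin{equation}\label{expo}
\gamma-1=2s\vartheta-12\delta\ge2s-\alpha\vartheta>0 .
\end{equation}
For $j\ge4$ define
\[
\Lambda_j=\chi(2^{-\gamma j}D_x)\chi(2^{-j}D_v),\qquad P_j=\Lambda_j-\Lambda_{j-1},\qquad h_j=f-\Lambda_{j-4}f .
\]
Our mollifier will be $2^{\lambda(t)j}P_j$, a dyadic block of the multiplier of \cite{AMUXY}. We take $\gamma$ slightly below the kinetic exponent $1+2s$, so that the commutator with the transport is also of lower order.

The symbol $p_j(\eta,\xi)$ of $P_j$ vanishes when $|\eta|\le2^{\gamma(j-1)}$ and $|\xi|\le2^{j-1}$. Hence $P_jh_j=P_jf$, and $P_j$ annihilates any product of at most three translates of $\Lambda_{j-4}f$. We write $P_j=\int\phi_j(z)\tau_z\,dz$, where $\phi_j$ is a fixed Schwartz function rescaled to $|y|\sim2^{-\gamma j}$, $|u|\sim2^{-j}$. The operators $\Lambda_j$ have the same form. They are uniformly bounded on the weighted spaces, and \eqref{holder} gives
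\begin{equation}\label{small}
\|h_j\|_4+\int|\phi_j(z)|\la u\ra^6\|\tau_zf-f\|_4\,dz\lesssim2^{-\alpha\vartheta j}.
\end{equation}

For fixed $k$ let $I_k=\int_{k^\perp}\Gamma\,dq$. Every monomial of $\Gamma$ has degree two or three, and contains a starred and an unstarred factor. So $I_k$ is a sum of terms $\pm\cM(f,\dots,f)$, where $\cM$ is multilinear and commutes with translations. We have the following paralinearization in the manner of Bony \cite{Bo}.

\begin{lemm}\label{para}
Uniformly in $k$, and for each $i$,
\begin{equation}\label{multi}
\|\cM(f_1,\dots,f_n)\|\lesssim\|f_i\|_{L^2_2}\prod_{l\ne i}\|f_l\|_4 .
\end{equation}
Moreover
\[
\Big\|P_j\cM(f,\dots,f)-\sum_i\cM(f,\dots,P_jf,\dots,f)\Big\|\lesssim2^{-\alpha\vartheta j}\|h_j\|_{L^2_2},
\]
where $P_jf$ stands in the $i$-th place.
\end{lemm}

\begin{proof}
If $f_i$ is unstarred, we bound the integral of a starred factor $f_l$ over $k^\perp$ by $C\|f_l\|_4$. If $f_i$ is starred, we first integrate the square of an unstarred factor over the plane $\omega\cdot v=p$. We then use $\int(\cR|f_i|(\omega,p))^2dp\lesssim\|\la v\ra^2f_i\|^2_{L^2_v}$, which is the Cauchy--Schwarz inequality on planes. This proves \eqref{multi}.

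We have $P_j\cM(f-h_j,\dots,f-h_j)=0$. In the expansion of this identity, the terms containing $h_j$ at least twice satisfy the required bound by \eqref{small} and \eqref{multi}. For a term containing it once, say $\cM(h_j,f,f)$, we write
\[
P_j\cM(h_j,f,f)-\cM(P_jf,f,f)=\int\phi_j(z)\big\{\cM(\tau_zh_j,\tau_zf,\tau_zf)-\cM(\tau_zh_j,f,f)\big\}dz,
\]
and use \eqref{small} and \eqref{multi} again.
\end{proof}

\begin{prop}\label{comm}
Let $r_j=P_jQ(f)-\cL P_jf+[v\cdot\nabla_x,P_j]f$. If the Fourier transform of $\varphi\in L^2$ is supported in $\{|\xi|\le2^{j+1}\}$, then
\[
|(r_j,\varphi)|\lesssim2^{(\gamma-1)j}\|h_j\|_{L^2_2}\|\varphi\| .
\]
\end{prop}

\begin{proof}
Up to sign, the symbol of $[v\cdot\nabla_x,P_j]$ is $\eta\cdot\nabla_\xi p_j$. It is $O(2^{(\gamma-1)j})$, and on its support $f$ and $h_j$ have the same Fourier transform. Next, $E$ is a cubic polynomial in translates of $f$, integrated against a finite measure. Thus $\|P_jE\|=\|P_j(E(f)-E(f-h_j))\|\lesssim\|h_j\|$.

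The kernel $\beta I_k=K\Delta f+\frac12JS$ is antisymmetric in $(v,v')$. Therefore
\[
\big(P_j(Q(f)-E),\varphi\big)=-\frac12\int\beta(k)\,(P_jI_k,\Delta\varphi)\,dk,\qquad\|\Delta\varphi\|\lesssim\min(1,2^j|k|)\|\varphi\| .
\]
Let $g=P_jf$, and note that $\|g\|_{L^2_2}\lesssim\|h_j\|_{L^2_2}$. By Lemma \ref{para} and \eqref{Gamma}, up to an error $O(2^{-\alpha\vartheta j}\|h_j\|_{L^2_2})$ in $L^2$, the function $P_jI_k$ equals
\[
\frac12\int_{k^\perp}\Big\{S_*\Delta g+S\,(g'_*-g_*)+\dot S\,(f'_*-f_*)+\dot S_*\Delta f\Big\}dq .
\]
Here $\dot S$ and $\dot S_*$ are the derivatives of $S$ and $S_*$ in the direction $g$, so $|\dot S|\le|g|+|g'|$ and $|\dot S_*|\le|g_*|+|g'_*|$.

The first term yields exactly $(\cL g,\varphi)$. By \eqref{multi} and \eqref{holder}, the last two terms have norm $O(|k|^\alpha\la k\ra^4\|h_j\|_{L^2_2})$. Since $S\le f+f'$, the second has norm $O(|k|\,\|\partial_p\cR g(\omega,\cdot)\|_{L^2_{x,p}})$. By \eqref{radon}, the integral of this over $\omega$ is $O(|k|\,\|g\|)$. Finally, because $\alpha<2s<1$,
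\[
\int\beta(k)\big(2^{-\alpha\vartheta j}+|k|^\alpha\la k\ra^4\big)\min(1,2^j|k|)\,dk\lesssim2^{(2s-\alpha\vartheta)j}.
\]
We conclude by \eqref{expo}.
\end{proof}

\section{Smoothing effect of weak solutions with pointwise bounds}\label{s4}

\begin{theo}\label{cond}
Let $f$ be a weak solution such that, for $t\in[t_0,T]$,
\begin{equation}\label{hyp}
\mu{\bf 1}_{B_2}(v)\le f\le1-\kappa,\qquad\|f(t)\|_m\le C_m\ \text{ for all }m ,
\end{equation}
with $\mu,\kappa>0$. Then for every $\tau>0$, $f(t)$ is bounded in $\cS$ for $t\in[t_0+\tau,T]$. The bounds depend only on $a,\tau,\mu,\kappa$ and the $C_m$.
\end{theo}

\begin{proof}
Lemma \ref{hold} below shows that \eqref{holder} holds uniformly on $[t_0+\tau/2,T]$. We work on this interval, with $j$ large. The function $g=P_jf$ is smooth and rapidly decreasing in $(x,v)$, is Lipschitz in $t$, and solves $\cT g=\cL g+r_j$. Proposition \ref{comm} gives
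\begin{equation}\label{e1}
\frac d{dt}\|g\|^2+\int\cD(g)\,dx\lesssim2^{(\gamma-1)j}\|h_j\|^2_{L^2_2}.
\end{equation}

To gain in $x$ we use a hypoelliptic multiplier; compare \cite{Bou}. Let
\[
m_j(\eta,\xi)=2^{-(\gamma+\vartheta)j}(\eta\cdot\xi)\,\chi(2^{-\vartheta j}\xi).
\]
On the support of $p_j$ we have $|m_j|\le4$ and $|\eta\cdot\nabla_\xi m_j|\lesssim2^{2s\vartheta j}$, since $\gamma-\vartheta=2s\vartheta$. If in addition $|\xi|<2^{\vartheta j}$, then $|\eta|\ge2^{\gamma(j-1)}$ and $\eta\cdot\nabla_\xi m_j=2^{-(\gamma+\vartheta)j}|\eta|^2$. Hence, on the whole support of $p_j$,
\[
\eta\cdot\nabla_\xi m_j\ge c2^{2s\vartheta j}-C|\xi|^{2s}.
\]
In Fourier variables $\cT$ is $\partial_t-\eta\cdot\nabla_\xi$. By \eqref{hyp} we have $K\lesssim|k|^{-3-2s}$, so $\cL$ maps $H^s_v$ into $H^{-s}_v$. We obtain
\begin{equation}\label{e2}
\frac d{dt}(m_j(D)g,g)+c2^{2s\vartheta j}\|g\|^2\lesssim\|g\|^2_{L^2_xH^s_v}+2^{(\gamma-1)j}\|h_j\|^2_{L^2_2}.
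\end{equation}

We now trade weights for small powers of $2^j$. By \eqref{hyp}, $\|h_j\|_{L^2_m}+2^{-j}\|\nabla_vg\|_{L^2_m}\le C_m$ for all $m$. We apply Proposition \ref{coer} with $R=2^{\delta j}$, and we split $h_j$ at $\la v\ra=2^{\delta j/2}$. For every $n$ this gives
\begin{align*}
\|g\|^2_{L^2_xH^s_v}&\le C2^{9\delta j}\Big(\int\cD(g)\,dx+\|g\|^2\Big)+C_n2^{-nj},\\
\|h_j\|^2_{L^2_2}&\le2^{2\delta j}\|h_j\|^2+C_n2^{-nj}.
\end{align*}
For a small constant $c_1$ put $\cE_j=\|g\|^2+c_12^{-9\delta j}(m_j(D)g,g)$, which is comparable to $\|g\|^2$. Let $\gamma_1=2s\vartheta-9\delta=\gamma-1+3\delta$. Combining \eqref{e1} and \eqref{e2} with the last two estimates, we get
\begin{equation}\label{e3}
\frac d{dt}\cE_j+c2^{\gamma_1j}\cE_j\le C2^{(\gamma_1-\delta)j}\|h_j\|^2+C_n2^{-nj}.
\end{equation}

We argue by induction as in \cite[Section 4]{AMUXY}. Assume that $\|P_jf\|\lesssim2^{-\lambda_0j}$ on $[t_1,T]$ for some $\lambda_0>0$, so that also $\|h_j\|\lesssim2^{-\lambda_0j}$. By \eqref{small}, this holds with $\lambda_0=\alpha\vartheta$ and $t_1=t_0+\tau/2$.

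Let $t_2\in]t_1,T]$ and $\lambda(t)=\lambda_0+N(t-t_1)$, with $N(t_2-t_1)=\delta/2$. By \eqref{e3}, on $[t_1,t_2]$,
\[
\frac d{dt}\big(2^{2\lambda(t)j}\cE_j\big)+\big(c2^{\gamma_1j}-2Nj\big)2^{2\lambda(t)j}\cE_j\le C2^{\gamma_1j}.
\]
For $j$ large in terms of $N$, this shows that $2^{2\lambda(t)j}\cE_j$ stays bounded. Thus $\|P_jf(t_2)\|\lesssim2^{-(\lambda_0+\delta/2)j}$, uniformly when $t_2-t_1$ is bounded below. Each step gains $\delta/2$ and costs as little time as we wish. So all Sobolev norms of $f$ are bounded on $[t_0+\tau,T]$. Interpolation with the decay in \eqref{hyp} finishes the proof.
\end{proof}

It remains to prove the H\"older continuity. We use the following particular case of \cite[Theorem 1.5]{IS1}. Let $l=l_1+l_\perp$ be the decomposition of $l=v'-v$ along a fixed line and its orthogonal plane. Let $\tilde K(t,x,v,v')$ be measurable and symmetric in $(v,v')$, with
\begin{equation}\label{cone}
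c\,{\bf 1}_{|l_1|\le|l_\perp|}\,|l|^{-3-2s}\le\tilde K\le C|l|^{-3-2s},
\end{equation}
and let $\tilde\cL U=\int\tilde K\Delta U\,dv'$. Suppose that $U\in C_tL^2\cap L^2_{t,x}H^s_v$ is bounded and solves $\cT U=\tilde\cL U+H$ on $]-1,0]\times\RR^6$, with $H\in L^2\cap L^\infty$. Then
\begin{equation}\label{IS}
\|U\|_{C^{\alpha_0}(]-1/2,0]\times B_{1/2}\times B_{1/2})}\lesssim\|U\|_{L^\infty}+\|H\|_{L^\infty},
\end{equation}
where $\alpha_0\in]0,1[$ and the constant depend only on $s$ and the constants in \eqref{cone}. Indeed, the cancellation hypothesis of \cite{IS1} is empty for symmetric kernels, the upper bound and the nondegeneracy are immediate, and the coercivity follows from Plancherel's formula.

We also use the kinetic form of Lions' lemma, see \cite{AIN}: if $e\in L^2_{t,x}H^s_v$ and $\cT e\in L^2_{t,x}H^{-s}_v$, then $e\in C_tL^2$ and $\frac d{dt}\|e\|^2=2\la\cT e,e\ra$.

\begin{lemm}\label{hold}
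Under \eqref{hyp}, there is $\alpha\in]0,s]$ such that \eqref{holder} holds uniformly on $[t_0+\tau,T]$, for every $\tau>0$.
\end{lemm}

\begin{proof}
By Proposition \ref{coer}, $\chi_Rf\in L^2_{t,x}H^s_v$ on $[t_0,T]$ for every $R\ge2$. Fix $t_1\in[t_0+\tau,T]$ and $(x_1,v_1)$, and put $V=\la v_1\ra$.

We use a change of variables of the type introduced in \cite{CSS,IS2}. Let $Al=V^{-1}l_1+l_\perp$, where $l_1$ is the component of $l$ along $v_1$. For $r\le1/4$ with $Vr^{2s}\le\tau$, set
\[
\tilde f(t,x,v)=f\big(t_1+Vr^{2s}t,\ x_1+Vr^{2s}tv_1+Vr^{1+2s}Ax,\ v_1+rAv\big).
\]
Since $\det A=1/V$, the function $\tilde f$ solves an equation of the form \eqref{div}. Its symmetric kernel is $r^{3+2s}K$, evaluated at $k=rAl$, and the other terms are multiplied by $Vr^{2s}$.

Let the new velocities $v,v'$ lie in $B_2$. The old ones are then within $1/2$ of $v_1$, and \eqref{hyp} gives
\[
{\bf 1}_{|\omega\cdot v_1|\le1}|k|^{-3-2s}\lesssim K\lesssim\la\omega\cdot v_1\ra^{-4}|k|^{-3-2s}.
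\]
Here $\omega=Al/|Al|$, and a direct computation shows that $|Al|\,\la\omega\cdot v_1\ra=|l|$. In particular $|\omega\cdot v_1|\le1$ when $|l_1|\le|l_\perp|$. So the new kernel satisfies \eqref{cone} on $B_2\times B_2$, with constants independent of $V$ and $r$. Let $\tilde K$ be equal to it on $B_2\times B_2$, and to $|l|^{-3-2s}$ elsewhere.

Take a smooth $\zeta$ with compact support in $]-1,0]\times B_1\times B_1$, equal to $1$ on $[-1/2,0]\times B_{1/2}\times B_{1/2}$. Then
\[
\cT(\zeta\tilde f)=\tilde\cL(\zeta\tilde f)+H+H_1 .
\]
The term $H$ collects $\tilde f\cT\zeta$, the commutator $-\int\tilde K\tilde f'\Delta\zeta\,dv'$, and the error due to the change of kernel for $v'\notin B_2$. Since $s<1/2$, it belongs to $L^2\cap L^\infty$, with $\|H\|_{L^\infty}\lesssim V^4$. The term $H_1$ is $Vr^{2s}\zeta$ times the last two terms of \eqref{div}. By \eqref{Jp},
\[
\sup_t\|H_1\|_{L^2(\RR^6)}\lesssim Vr^{2s}(r^3/V)^{-s/3}\lesssim V^2r^s .
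\]

Let $U$ solve $\cT U=\tilde\cL U+H$ with $U(-1)=0$. To construct it, restrict $\tilde K$ to $|l|>\eps$ and let $\eps\to0$. The maximum principle and the energy estimate pass to the limit, so that $|U|\le\|H\|_{L^\infty}$ and $U\in L^2_{t,x}H^s_v$. By \eqref{IS}, the $C^{\alpha_0}$ norm of $U(0)$ on $B_{1/2}\times B_{1/2}$ is $O(V^4)$. Lions' lemma gives $\|(\zeta\tilde f-U)(0)\|_{L^2}\lesssim V^2r^s$.

Now consider the box $\{|x-x_1|<r_1^{1+2s},\ |v-v_1|<r_1\}$, where $Vr_1\le r/2$. In the new variables it lies in $\{|x|,|v|<Vr_1/r\}$ and has measure at least $cV^{-1}(r_1/r)^9$. The mean oscillation of $f(t_1)$ on the box is therefore at most
\[
CV^5\big\{(r_1/r)^{\alpha_0}+(r/r_1)^5r^s\big\}.
\]
With $r_1=r^{1+s/10}$ this is at most $CV^Cr_1^{\alpha_1}$, for some $\alpha_1>0$. The restrictions on $r$ only exclude $r_1\ge cV^{-C}$, where such a bound is trivial.

For $r_1\le1$ the mean oscillation is also $O(V^{-m})$ for every $m$. Hence it is $O(V^{-4}r_1^{\alpha_1/2})$. The boxes are the balls of a translation invariant doubling metric, so Campanato's criterion gives \eqref{holder} with $\alpha=\min(s,\alpha_1/2)$.
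\end{proof}

\section{Smoothing effect of weak solutions with finite moments}\label{s5}

We now derive \eqref{hyp} from Definition \ref{def} and \eqref{data}. The constants in this section depend only on $a$, $\kappa$, $\mathsf B$, the norms $\|f_0\|_m$, the bounds on the moments in (i), and an upper bound $T_*$ for $T$.

\begin{lemm}\label{level}
Let $\psi$ and $g=(\pm(f-\psi))_+$ be as in {\em (iii)}, with $\nabla_v\psi\in L^\infty_{t,x}L^2_v$. In the case of the minus sign, assume that $\psi$ has compact support. Put
\[
\Upsilon=\mp\cT\psi+C_1\psi(1-\psi)+C_1\int K|\Delta\psi|\,dv' ,
\]
where $C_1$ depends only on $a$. Then, in the sense of distributions,
\begin{gather}
\frac12\frac d{dt}\|g\|^2+\frac16\int\cD(g)\,dx\le C\|g\|^2+(g,\Upsilon),\label{L1}\\
\cT(g^2)\le\cL(g^2)+\int|J||\Delta g|\,dv'+Cg+2{\sf e}*g+2g\Upsilon_+ .\label{L2}
\end{gather}
For any $\eps_0>0$, \eqref{L1} remains true if we subtract $\int_{|k|>\eps_0}W\Theta\,w'\,d\nu$ from $\Upsilon$, where $w=(\mp(f-\psi))_+$.
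\end{lemm}

\begin{proof}
By \eqref{up}, $\cD(g)$ is integrable in $(t,x)$. We may therefore test (iii) with $\chi_R(v)$ times a function of $t$, and let $R\to\infty$. It suffices to estimate $\pm gQ_\eps(f)$ uniformly in $\eps<\eps_0$, and we omit $\eps$ from the notation.

Where $g>0$ we have $\pm\Delta f=\Delta g-w'\pm\Delta\psi$ and $f(1-f)\le\psi(1-\psi)+g$. By \eqref{nondiv}, \eqref{exch}, \eqref{JK} and \eqref{canc}, at such points
\[
\pm Q(f)\le\int K_f\Delta g\,dv'+Cg+{\sf e}*g+C\psi(1-\psi)+4\int K|\Delta\psi|\,dv'-\int W\Theta\,w'\,d\nu .
\]
Since $g\Delta g\le\frac12\Delta(g^2)$ and $|\Delta(g^2)|\le2|\Delta g|$, this gives \eqref{L2}.

For \eqref{L1}, put $\mathfrak p=(1-2f)g=(1-2\psi)g\mp2g^2$. The symmetries of $K$ and $J$ give
\[
\iint K_f\,g\,\Delta g=-\frac12\cD(g)+\frac14\iint J\,(\mathfrak p+\mathfrak p')\Delta g .
\]
With $\Pi=(1-2\psi)g^2\mp\frac43g^3$ we have the identity
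\begin{equation}\label{cubic}
(\mathfrak p+\mathfrak p')\Delta g=\Delta\Pi\mp\tfrac23(\Delta g)^3+2gg'\Delta\psi .
\end{equation}
By \eqref{canc}, $\iint J\Delta\Pi=-2\int\Pi\int J\,dv'dv\lesssim\|g\|^2_{L^2_v}$. Since $|J|\le2K$ and $|\Delta g|\le1$, the cubic term contributes at most $\frac13\cD(g)$. The last term contributes at most $\int g\int K|\Delta\psi|\,dv'dv$. This proves \eqref{L1}.
\end{proof}

In particular, if $g$ vanishes at some time and $\Upsilon\le0$ on $\{g>0\}$ afterwards, then $g$ remains zero. We call this the comparison principle. With the plus sign and $\psi=1-\kappa e^{-C_1t}$ it gives
\begin{equation}\label{desat}
f\le1-\kappa_1,\qquad\kappa_1=\kappa e^{-C_1T_*}.
\end{equation}

\begin{prop}\label{decay}
For every $m$ we have $\sup_{[0,T]}\|f(t)\|_m\le C_m$.
\end{prop}

\begin{proof}
For $m\ge4$ and $\lambda\ge\|f_0\|_m$, let $\psi_\lambda=\min(1,\lambda e^{C_2t}\la v\ra^{-m})$ and $g_\lambda=(f-\psi_\lambda)_+$. Then $g_\lambda(0)=0$ and $|\Delta\psi_\lambda|\lesssim\psi_\lambda\la v\ra^{-1}|k|\la k\ra^{m+1}$. Where $g_\lambda>0$ we have $\psi_\lambda<1$, so by \eqref{up}
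\begin{equation}\label{Ups}
\Upsilon\le\psi_\lambda\big(-C_2+C_1+C_3\rho^{2/3}\la v\ra^{-1}\big),
\end{equation}
with $C_3$ depending only on $a$ and $m$. If $\rho$ is bounded, we take $C_2$ large and conclude by comparison. Since $\rho\lesssim\|f\|_4$, it remains to treat $m=4$.

We take $C_2=C_1+C_3$. On $\{g_\lambda>0\}$ we then have $\Upsilon\le C_3\rho^{2/3}{\bf 1}_\cB$, where
\[
\cB=\{(t,x,v):\la v\ra\le\rho(t,x)^{2/3}\}.
\]
Let $R(t,x)=2+2\int f\la v\ra\,dv$. By \eqref{rhoLp}, $R\in L^\infty_tL^p_x$ for all $p<\infty$. On $\cB$ we have $\la v\ra\le R$ and $\rho\ge1$, hence $\int_{B_R}f\,dv\ge1/2$. Define
\[
Z_\lambda=\cB\cap\{g_\lambda>0\},\qquad z(\lambda)=\int_{Z_\lambda}R^2\,dvdxdt\lesssim\iint R^5dxdt\lesssim1 .
\]
We show that $z$ vanishes for large $\lambda$. As in \cite{GIMV}, De Giorgi's iteration is fed by velocity averaging \cite{GLPS}. Here the averaging step uses no ellipticity.

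\smallskip\noindent{\bf Step 1.}
Write $g=g_\lambda$ and $\cH(t,x)=\cD(g)+\|g\|^2_{L^2_v}$. By \eqref{L1} and Gronwall's lemma,
\begin{equation}\label{energy}
\sup_t\|g\|^2+\iint\cH\,dxdt\lesssim z(\lambda).
\end{equation}

\smallskip\noindent{\bf Step 2.}
Fix $s<s'<1/2$. By \eqref{L2} we have $\cT(g^2)\le\cF$, where
\[
\cF=\cL(g^2)+\int|J||\Delta g|\,dv'+CRg+2{\sf e}*g .
\]
We claim that $\|\cF\|_{H^{-s'}_v}\lesssim R\,\cH^{1/2}$. For $\cL(g^2)$ this follows from \eqref{up} and $\cD(g^2)\le4\cD(g)$. The second term is at most $(2\int K(\Delta g)^2dv')^{1/2}(\int|J|dv')^{1/2}$. By \eqref{Jp}, it satisfies the claimed bound in $L^{6/(3+s)}_v\subset H^{-s/2}_v$. The other terms are clear.

By H\"older's inequality and \eqref{energy}, the norm of $\cF$ in $L^2_tL^p_xH^{-s'}_v$ is $O(z(\lambda)^{1/2})$ for every $p<2$. The same therefore holds in $L^2_tH^{-\eps}_xH^{-s'}_v$ for every $\eps>0$.

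Let $G(t,x)=\int g^2\la v\ra^{-4}dv$. Integration along characteristics gives $0\le G\le G_1$, where
\[
\hat G_1(t,\eta)=\int_0^t\widehat{\la v\ra^{-4}\cF}\big(t',\eta,(t-t')\eta\big)\,dt' .
\]
The Fourier transform of $\la v\ra^{-4}$ is $ce^{-|\xi|}$. By the Cauchy--Schwarz inequality,
\[
\big|\widehat{\la v\ra^{-4}\cF}(t',\eta,\xi_1)\big|^2\lesssim\la\xi_1\ra^{2s'}\int e^{-|\xi_1-\xi|}\la\xi\ra^{-2s'}|\hat\cF(t',\eta,\xi)|^2d\xi .
\]
Since $\int_0^Te^{-|t\eta-\xi|}dt\lesssim\la\eta\ra^{-1}$, we find
\[
\int_0^T|\hat G_1(t,\eta)|^2dt\lesssim\la\eta\ra^{2s'-1}\int_0^T\!\!\int\la\xi\ra^{-2s'}|\hat\cF(t',\eta,\xi)|^2d\xi dt' .
\]
Thus $G_1$ is $O(z(\lambda)^{1/2})$ in $L^2_tH^{1/2-s'-\eps}_x$, and hence in $L^2_tL^{p_1}_x$ for some $p_1>2$. Also $G\lesssim\|g\|_{L^2_v}$, so $G$ is $O(z(\lambda)^{1/2})$ in $L^\infty_tL^2_x$. By interpolation there is $p_2>2$ such that
\begin{equation}\label{avg}
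\|G\|_{L^{p_2}_{t,x}}\lesssim z(\lambda)^{1/2}.
\end{equation}

\smallskip\noindent{\bf Step 3.}
For $d>0$, let $n(t,x)$ be the measure of the section of $Z_{\lambda+d}$ at $(t,x)$. On this section $|v|\le R$ and $g\ge dR^{-4}$. If it is not empty, Proposition \ref{coer} applies with $\mu=1/2$, thanks to \eqref{desat}. Using the embedding $H^s\subset L^{6/(3-2s)}$ and the definition of $G$, we get
\[
n^{1-2s/3}\lesssim d^{-2}R^{17}\cH,\qquad n\le d^{-2}R^{12}G .
\]
For $0<c_1<1$ let $c_2=1-c_1(1-2s/3)$. The ratio $(1-c_1)/c_2$ takes all values in $]0,1[$. We choose it in $]1/p_2,1/2[$, so that
\[
c_1+c_2/p_2<1<c_1+c_2/2 .
\]
By H\"older's inequality, \eqref{energy}, \eqref{avg} and the integrability of all powers of $R$,
\[
z(\lambda+d)=\iint R^2n\lesssim d^{-2(c_1+c_2)}\iint R^C\cH^{c_1}G^{c_2}\lesssim d^{-2(c_1+c_2)}z(\lambda)^{c_1+c_2/2}.
\]
The last exponent exceeds $1$. Stampacchia's lemma \cite[Chapter II, Lemma B.1]{KS} gives $z(\lambda)=0$ for some $\lambda\le C$. By \eqref{energy}, $g_\lambda=0$.
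\end{proof}

The lower bound is a mass spreading argument in the spirit of \cite{HST}.

\begin{prop}\label{lower}
For every $t_0>0$ there is $\mu>0$ such that $f\ge\mu$ on $[t_0,T]\times\TT^3\times B_2$.
\end{prop}

\begin{proof}
To obtain a uniform $\mu$, we consider together all weak solutions with $T\le T_*$ that obey the same bounds. Let $\cP$ be the relatively open set of points of $[0,T_*]\times\TT^3\times\RR^3$ having a neighbourhood on which all of them, where defined, are essentially bounded below by one positive constant. By compactness it suffices to show that $\cP$ contains every point with $t>0$. We use Lemma \ref{level} with the minus sign. By Proposition \ref{decay} and \eqref{up}, $\int K|\Delta\psi|dv'\lesssim\|\nabla_v\psi\|_{L^\infty}$.

\smallskip\noindent{\bf Step 1.}
We show that for $t>0$ each section $\cP_{t,x}\subset\RR^3$ is empty or the whole space. Otherwise it contains an open ball with a boundary point $v_1\notin\cP_{t,x}$. Choose $k_0\perp q_0$ with $0<|k_0|\ll|q_0|\ll1$, such that $v_1+k_0$ and $v_1+q_0$ lie in this ball. By \eqref{a}, $W$ is bounded below near $(k_0,q_0)$. By \eqref{desat}, $\Theta\ge\kappa_1^2f'_*$. Hence there are $c,\eps_0>0$ and a neighbourhood $\mathcal U$ of $(t,x,v_1)$ on which
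\[
\int_{|k|>\eps_0}W\Theta\,(f'-c)_+\,d\nu\ge c .
\]
Let $\psi=\eps\zeta$, where $\zeta\ge0$ is smooth, compactly supported in $\mathcal U\cap\{t>0\}$, and positive at $(t,x,v_1)$. Then $\Upsilon\le C\eps$. For small $\eps$, the last assertion of Lemma \ref{level} gives $f\ge\psi$. So $v_1\in\cP_{t,x}$, a contradiction.

\smallskip\noindent{\bf Step 2.}
Let $\zeta\in C^1(\TT^3;[0,1])$, $d>0$ and $v_1\in\RR^3$. Suppose that the solutions are bounded below at time $t_1$ on $\operatorname{supp}\zeta\times\{|v-v_1|\le1/d\}$. For $t\ge t_1$ put
\[
\Phi=\zeta\big(x-(t-t_1)v\big)-d|v-v_1|-C_4\big(T_*\|\nabla\zeta\|_{L^\infty}+d\big)(t-t_1),
\]
and $\psi=\eps e^{-C_1(t-t_1)}\Phi_+$. If $C_4$ is a large constant, then $\Upsilon\le0$ on $\{\psi>0\}$. For small $\eps$, comparison gives $f\ge\psi$. Thus $\{\Phi>0,\ t>t_1\}\subset\cP$.

\smallskip\noindent{\bf Step 3.}
We apply Step 2 three times, each time followed by Step 1.

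First take $t_1=0$, with $\zeta$, $v_1$ and a large $d$ adapted to the ball $\mathsf B$. For every small $t_2>0$ we get a nonempty open set $O$ with $\{t_2\}\times O\times\RR^3\subset\cP$.

Next start from $t_2$, with $v_1=0$ and $\zeta$ supported in $O$ and equal to $1$ at some point $x_2$. Let $t_3-t_2>0$ be small. For any $x$, pick $v$ with $x-(t_3-t_2)v=x_2$. Then $\Phi(t_3,x,v)>0$ if $d$ is small. Hence $\{t_3\}\times\TT^3\times\RR^3\subset\cP$.

Finally start from $t_3$ with $\zeta\equiv1$, and let $d\to0$. This shows that $\cP$ contains all points with $t>t_3$. As $t_3$ is arbitrarily small, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 1)]
By \eqref{desat} and Propositions \ref{decay} and \ref{lower}, \eqref{hyp} holds for every $t_0>0$. Theorem \ref{cond} shows that $f$ is bounded in $\cS$ on $[t_0,T]$ for every $t_0>0$, with constants depending only on $t_0$ and on the quantities listed at the beginning of this section. By \eqref{nondiv} and \eqref{canc}, $Q$ is a continuous polynomial map of $\cS$ into itself. The equation then gives the smoothness in time.
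\end{proof}

\section{Global existence and uniqueness}\label{s6}

We first show that the moments required in Definition \ref{def} are propagated. This is where the scaling observed in \cite{GH} enters.

\begin{lemm}\label{mom}
If $f\in C^1([0,T];\cS)$ solves \eqref{eq} and $0\le f\le1$, then for $m\ge2$
\[
\|f(t)\|_{L^2_m}\le e^{C_mt}\|f_0\|_{L^2_m},
\]
where $C_m$ depends only on $a$ and $m$.
\end{lemm}

\begin{proof}
Fix $(t,x)$. Let $\Psi=\la v\ra^{2m}$ and $\cE=\int f^2\Psi\,dv$, and write $\bar h=(h+h')/2$. Put $\mathfrak p=f-2f^2$ and $\Pi=f^2-\frac43f^3$. By \eqref{Gamma}, \eqref{exch} and \eqref{canc}, $\int Q(f)f\Psi\,dv$ equals $O(\cE)$ plus
\begin{align*}
\iint K_ff\Psi\Delta f={}&-\frac12\iint K\big\{\bar\Psi(\Delta f)^2+\bar f\,\Delta f\,\Delta\Psi\big\}\\
&+\frac14\iint J\big\{(\mathfrak p+\mathfrak p')\bar\Psi+\tfrac12\Delta\mathfrak p\,\Delta\Psi\big\}\Delta f .
\end{align*}
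We use \eqref{cubic} with $\psi=0$, together with $|\Delta\mathfrak p|\le6\bar f$ and $|J|\le2K$. The expression is then at most
\[
-\frac16\iint K\bar\Psi(\Delta f)^2+C\iint K\bar f\,|\Delta f|\,|\Delta\Psi|-\frac12\int\Pi\int J\bar\Psi\,dv'dv .
\]
By Young's inequality and \eqref{up}, the first two terms together are at most
\[
C\iint K\bar f^2\frac{(\Delta\Psi)^2}{\bar\Psi}\lesssim\rho^{2/3}\int f^2\Psi\la v\ra^{-2}dv .
\]
Taylor's formula for $\Psi$, \eqref{up} and \eqref{canc} give
\[
\Big|\int J\bar\Psi\,dv'\Big|\lesssim\Psi\big(1+\rho^{1/3}\la v\ra^{-1}+\rho^{2/3}\la v\ra^{-2}\big).
\]
Since $|\Pi|\le f^2$, we obtain
\[
\int Q(f)f\Psi\,dv\lesssim\cE+\rho^{2/3}\int f^2\Psi\la v\ra^{-2}dv .
\]
Let $\ell=\cE^{1/(2m+3)}$. We split the integrals at radius $\ell$ and use $f\le1$ in the inner part. This gives $\rho\lesssim\ell^3$ and $\int f^2\Psi\la v\ra^{-2}dv\lesssim\ell^{-2}\cE$. Hence $\int Q(f)f\Psi\,dv\lesssim\cE$, and we integrate in $x$.
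\end{proof}

We also need a maximum principle for the operator $\cA$ of \eqref{nondiv}. Let $h\in C^1([t_1,t_2];\cS)$ solve $\cT h=\cA h+r$. At a point where $\pm\la v\ra^mh$ attains the value $\|h\|_m$, we have $\nabla_xh=0$ and $\pm\la v\ra^m\Delta h\le C_m\|h\|_m|k|\la k\ra^m$. By \eqref{up},
\begin{equation}\label{mp}
\|h(t)\|_m\le\|h(t_1)\|_m+\int_{t_1}^t\big\{C_m(1+\|f\|_4)\|h\|_m+\|r\|_m\big\}dt' .
\end{equation}
This also holds for the truncated operators, uniformly in $\eps$. For $m\ge4$ put $Y_{n,m}=\max_{i\le n}\|\nabla^i_{x,v}f\|_m$.

\begin{lemm}\label{loc}
If $f_0\in\cS$ and $0\le f_0\le1$, then \eqref{eq} has a solution $f\in C^\infty([0,T];\cS)$ with $0\le f\le1$. The time $T>0$ depends only on an upper bound for $Y_{1,4}(0)$.
\end{lemm}

\begin{proof}
The map $Q_\eps$ is a bounded cubic polynomial on the Banach space of functions with $\la v\ra^m\nabla^if\in C_0(\TT^3\times\RR^3)$ for $i\le n$. So $\cT f=Q_\eps(f)$ has a local solution in each of these spaces. By Leibniz' rule and Gronwall's lemma, this solution stays in $\cS$ as long as $\|f\|_4$ is bounded.

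To see that $0\le f\le1$, replace $f$ by $\min(1,f_+)$ inside $Q_\eps$, as in \cite{D}. The new right-hand side is nonnegative where $f\le0$ and nonpositive where $f\ge1$. The solution of the modified problem therefore stays in $[0,1]$, and by uniqueness it coincides with $f$.

We now differentiate \eqref{nondiv}. For $n\ge0$ we get $\cT\nabla^nf=\cA\nabla^nf+r$. The remainder $r$ consists of $[v\cdot\nabla_x,\nabla^n]f$, of $\nabla^n(f(1-f)\cC f)$, and of the terms
\[
\int W\,\nabla^i\Theta\;\Delta(\nabla^{n-i}f)\,d\nu,\qquad1\le i\le n .
\]
Every monomial of $\Theta$ contains a starred factor, whose integral over $k^\perp$ is controlled by the norm $\|\cdot\|_4$. Also $\|\Delta h\|_m\lesssim|k|\la k\ra^m\|\nabla_vh\|_m$ and $\int\beta|k|\la k\ra^mdk<\infty$. Each resulting product carries at most $n+1$ derivatives, and no factor carries more than $n$.

Together with \eqref{canc}, this gives $\|r\|_m\le\mathsf P\,Y_{n,m}$ uniformly in $\eps$. Here $\mathsf P$ is a polynomial in $Y_{1,4}$ if $n\le1$, and in $Y_{n-1,m}$ if $n\ge2$. By \eqref{mp}, $Y_{1,4}$ is bounded on an interval independent of $\eps$. By induction, so is every $Y_{n,m}$ on the same interval. We let $\eps\to0$ by Ascoli's theorem.
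\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts 2) and 3)]
Suppose first that $f_0\in\cS$. Let $f$ be the solution of Lemma \ref{loc}, continued to a maximal interval $[0,T_*[$. It is a weak solution on $[0,T]$ for every $T<T_*$.

If $T_*<\infty$, Lemma \ref{mom} and $\|f\|_{L^1_m}\lesssim\|f\|_{L^2_{m+2}}$ bound its moments independently of $T$. The estimates of part 1) then bound $Y_{1,4}$ on $[T_*/2,T_*[$, and Lemma \ref{loc} extends $f$ beyond $T_*$. Hence $T_*=\infty$.

For a general $f_0$, let $f^n$ be the global solutions issued from mollifications of $f_0$. These data satisfy \eqref{data} uniformly, with a smaller ball. By Lemma \ref{mom} and part 1), a subsequence converges in $C^\infty(]0,\infty[;\cS)$ to a classical solution $f$. The norms $\|f^n(t)\|_m$ are uniformly bounded on bounded time intervals.

Inequality \eqref{L1} with $\psi=0$ and Fatou's lemma give $\iint\cD(f)\,dxdt<\infty$ on bounded intervals, and $\|f(t)\|\le e^{Ct}\|f_0\|$. For a test function $\varphi$, the quantity $(Q(f^n),\varphi)$ is bounded uniformly in $n$ and in $t\le1$. So $f(t)\to f_0$ weakly as $t\to0$. By the bound on $\|f(t)\|$ the convergence is strong in $L^2$, and by the decay it is strong in $L^1$. This proves part 2).

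Finally let $f_0\in\cS$. Let $f^\sharp$ be the smooth solution just constructed, and let $f$ be any weak solution. By part 1), $\rho$ is bounded. For a large $C$ and any $\eps>0$, the comparison principle applies to the barriers
\[
\min\big(1,f_0(x-tv,v)+Ct\big)\quad\text{and}\quad\big(f_0(x-tv,v)-\eps-Ct\big)_+ .
\]
It gives $|f(t,x,v)-f_0(x-tv,v)|\le Ct$. In view of the decay, $h=f-f^\sharp$ satisfies $\|h(t)\|_4\to0$ as $t\to0$.

For $t>0$ the function $h$ is smooth. It solves $\cT h=\cA h+r$, where $\cA$ is attached to $f$ and
\[
r=\int W\big(\Theta[f]-\Theta[f^\sharp]\big)\Delta f^\sharp\,d\nu+f(1-f)\,\cC h+(1-f-f^\sharp)\,h\,\cC f^\sharp .
\]
Since $\|\nabla_vf^\sharp\|_4$ is bounded on $[0,T]$, we have $\|r\|_4\lesssim\|h\|_4$. We apply \eqref{mp} and Gronwall's lemma on $[t_1,T]$, and let $t_1\to0$. This gives $h=0$ and proves part 3).
\end{proof}

\end{document}
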